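\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,booktabs,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rob}{\mathrm{rob}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Scale-free primal-dual coordinate descent\\ and nearly linear time backward error for linear programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a primal-dual coordinate method for minimizing $\sum_i h_i((Ax)_i)$ that learns its diagonal step sizes and sampling probabilities as it runs. Outside logarithms, its running time contains no norm, width, radius or condition number. In time $\tilde O(\nnz(A)/\rho)$, it reaches in expectation the best objective value that can be guaranteed when every entry of $A$ is uncertain by a relative amount $\rho$. As a consequence, every solvable linear program can be solved to componentwise backward error $\varepsilon$ in time $\tilde O(\nnz(A)/\varepsilon)$. Width-independent guarantees of this kind were available for programs with nonnegative data; here the signs are arbitrary. A system of linear inequalities with componentwise margin $\rho$ is solved exactly in time $\tilde O(\nnz(A)/\rho)$. The notation $\tilde O$ hides logarithms of the size, of bounds on the data and the solution, and of an additive tolerance.
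\end{abstract}

\section{Introduction}
Our subject is the convex problem
\begin{equation}\label{eq:prob}
\min_{x\in\R^n}\ F(x):=\sum_{i=1}^m h_i\big((Ax)_i\big),
\end{equation}
where $A$ has $N$ nonzero entries and each $h_i$ is a convex function of one variable. A separable regularizer is included by appending identity rows to $A$, and constraints are included through penalties. Linear programs, Lasso and support vector machines all take this form.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
Method & Linear program & Error in row $i$ & Time\\
\midrule
\cite{AO19,WRM16,DK26} & packing or covering & $\varepsilon|b_i|$ & $N/\varepsilon$\\
\cite{Young14} & mixed packing-covering & $\varepsilon|b_i|$ & $N/\varepsilon^2$\\
\cite{BSW19} & mixed packing-covering & $\varepsilon|b_i|$ & $wN/\varepsilon$\\
\cite{Sherman17} & arbitrary signs & $\varepsilon\|A\|_{\infty\to\infty}R$ & $N/\varepsilon$\\
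\cite{CLS19} & arbitrary signs & high accuracy & matrix multiplication\\
Corollary~\ref{cor:lp} & arbitrary signs & $\varepsilon(|A|x)_i+\delta$ & $N/\varepsilon$\\
\bottomrule
\end{tabular}
\caption{Methods for $Ax\le b$, $x\ge0$, when a solution exists in $[0,R]^n$. Logarithms, including $\log(1/\delta)$, are omitted. The width $w$ is the largest number of nonzeros in a row.}
\label{tab:1}
\end{table}

Primal-dual methods and their coordinate versions \cite{PC11,CERS18,AFC20} are standard tools for \eqref{eq:prob}. The PURE-CD method of Alacaoglu, Fercoq and Cevher \cite{AFC20} uses random extrapolation to combine sparse updates with large diagonal step sizes $\tau,\sigma$. The bounds for these methods involve the distance to a solution in the metric that the step sizes define.

No rule based on $A$ alone can choose this metric well. Take $A=I_2$, so that $\tau_j\sigma_j\le1$. The product $\|x_\star\|_{\tau^{-1}}\|y_\star\|_{\sigma^{-1}}$ is at least $1$ for one of the solutions $(x_\star,y_\star)=(e_1,e_2)$ and $(e_2,e_1)$. Step sizes tuned to either solution make it arbitrarily small. The issue is also practical. In the experiments of \cite{AFC20}, agnostic step sizes sometimes lose to step sizes that use the regularization parameter, and linear programming solvers depend on scaling heuristics \cite{PDLP}.

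Linear programs with nonnegative data are the known exception. They admit width-independent algorithms, which satisfy each constraint to relative accuracy in nearly linear time (Table~\ref{tab:1}). There the right-hand side tells the algorithm the scale of each constraint. With mixed signs, this scale is the size of the terms that cancel at the unknown solution.

\paragraph{Contributions.}
We show that these scales can be learned at polylogarithmic cost while keeping the accelerated rate. Our method, SURE-CD (scale-free updates with random extrapolation and coordinate descent), has the following guarantees.
\begin{itemize}
\item In time $\tilde O(N/\rho)$ it competes with every point $x$ in a box, even when $x$ is charged for the worst relative perturbation of size $\rho$ in the entries of $A$ (Theorem~\ref{thm:main}). Rescaling rows or variables changes only the logarithms.
\item It solves linear programs to componentwise backward error $\varepsilon$ in time $\tilde O(N/\varepsilon)$ (Corollary~\ref{cor:lp}). To our knowledge, even $\tilde O(N\,\mathrm{poly}(1/\varepsilon))$ was not known for arbitrary signs.
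\item It solves a system of inequalities exactly, in time governed by the margin under the best diagonal scaling, without being given that scaling (Corollary~\ref{cor:exact}).
\end{itemize}

\section{Preliminaries}
\subsection{Notation}
Absolute values and inequalities between vectors or matrices are entrywise, and $\one$ is the all-ones vector. The convex conjugate of $h$ is $h^*$. Logarithms are natural. We write $\E_k$ for expectation conditioned on the history before iteration $k$. Running times count operations on real numbers, including exponentials, logarithms and uniform random draws.

\subsection{Optimality}
The \emph{robust objective} at level $\rho$ is
\begin{equation}\label{eq:rob}
F^{\rob}_\rho(x)=\max_{|E|\le\rho|A|}\sum_i h_i\big(((A+E)x)_i\big)
=\sum_i\ \max_{|s|\le\rho(|A||x|)_i}h_i\big((Ax)_i+s\big).
\end{equation}
This is the model of relative data uncertainty used in \cite{BN00}. The perturbations preserve the sparsity pattern and do not depend on the units of the rows or variables.

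A point $x\ge0$ has \emph{componentwise backward error} $\varepsilon$ for $Ax\le b$ if $Ax-b\le\varepsilon|A|x$. Equivalently, $(A+E)x\le b$ for some $|E|\le\varepsilon|A|$. This is the Oettli--Prager criterion \cite{OP64}, the usual notion of backward error for sparse problems \cite{ADD89}. We allow an additional absolute error $\delta$, at a cost polylogarithmic in $1/\delta$.

\begin{assumption}\label{as:1}~\\
$\triangleright$ $A$ has no zero row or column, and $|A_{ij}|\le K$ for some $K\ge1$.\\
$\triangleright$ Each $h_i\colon\R\to\R$ is convex and $K$-Lipschitz, and we know whether it is nondecreasing, nonincreasing or neither.\\
$\triangleright$ Scalar problems of the form $\max_{s\ge\gamma}\{ws-t\,h_i^*(\pm(s-\gamma))-\sigma s\log s\}$, with $t,\sigma,\gamma>0$, are solved in unit time when feasible.
\end{assumption}
The last item is an entropic proximal step. For linear, hinge and absolute-value functions, its solution is a clipped exponential. Throughout, $\rho,\varepsilon,\delta\in(0,1]$ and $R\ge1$. The constants $K$ and $R$ enter our bounds only through logarithms.

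\section{Algorithm}
We state the method for \emph{nondecreasing} $h_i$ and $x\ge0$. Section~\ref{sec:erg} removes both restrictions. Set
\[
U=K+R,\quad W=NKU^2,\quad T=20W/\delta,\quad \gamma=1/T,\quad L=\log(UT),\quad \mu=\frac{\rho}{2L}.
\]
Primal and dual variables are treated alike. There are $d=n+m$ coordinates, indexed by $a$ and $b$, and a vector $X\in\R^d$ splits as $(X^x,X^y)$. Let
\[
S=\begin{bmatrix}0&-A^\top\\ A&0\end{bmatrix},\qquad B=|S|.
\]
For a primal coordinate, $\phi_a$ is the indicator of $[\gamma,R+\gamma]$. For the dual coordinate of row $i$, $\phi_a(s)=h_i^*(s-\gamma)$. Every $\phi_a$ has domain in $[\gamma,U]$. We use the entropy and its divergence,
\[
\psi(s)=s\log(s/\gamma)-s+\gamma,\qquad D(s,v)=s\log(s/v)-s+v.
\]
On $[\gamma,U]$ we have $0\le\psi(s)\le Ls$ and $0\le\psi'(s)\le L$. Given a clock $t$, an accumulated vector $X$ and inverse step sizes $\sigma_a$, define
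\[
G_a(s)=(SX)_a\,s-t\phi_a(s)-\sigma_a\psi(s),\qquad \hat v_a=\argmax_s G_a(s).
\]

To motivate the method, consider the flow $\dot X=\hat v$ with $\sigma=\mu BX$. Since $S$ is skew-symmetric and $\sigma$ increases,
\[
\frac{\mathrm d}{\mathrm dt}\sum_a\max G_a\le-\sum_a\phi_a(\hat v_a).
\]
This is the dual averaging inequality. Moreover, the entropy term shifts the argument of $h_i$ by at most $L\sigma_i/t$, a small fraction of $(|A|X^x)_i/t$. So the flow has the error we want, and the difficulty is to simulate it.

Coordinate $a$ moves at a speed of order $(B\hat v)_a/\sigma_a$. This speed can have tall spikes, at different times for different coordinates, so a common step size would be too small. However, its integral over time is $\mu^{-1}$ times the growth of $\log(BX)_a$, which is only $\tilde O(1/\rho)$. We therefore give each coordinate its own clock.

Each coordinate shows its neighbors a frozen value $v_a$, which is refreshed $\tilde O(1/\rho)$ times. The value $v_a$ can then be wrong by a constant factor, far more than $\rho$. Random extrapolation removes this bias. When $a$ is sampled, we add to $X_a$ a multiple of $z_a-v_a$, where
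\begin{equation}\label{eq:z}
z_a=\argmax_s\Big\{G_a(s)+\frac{\sigma_a}{2}D(s,v_a)\Big\},\qquad
H_a=\max_s\Big\{G_a(s)+\frac{\sigma_a}{2}D(s,v_a)\Big\}.
\end{equation}
The maximized function is strictly concave: it is $G_a$ with half of the entropy linearized at $v_a$. The point $z_a$ plays the role of the over-relaxed point $2\hat v_a-v_a$. Refreshing $v_a$ lowers $H_a$, and this pays for the variance of the extrapolation.

\begin{algorithm}[t]
\caption{SURE-CD}\label{alg:1}
\begin{algorithmic}[1]
\STATE $t\gets1$, $X\gets\one$, $Y\gets\one$. Refresh every coordinate, where \emph{refreshing} $a$ means, in this order:\\
\quad $\sigma_a\gets\mu(BY)_a$,\quad $\omega_a\gets Y_a$,\quad $t_a\gets t$,\quad $\ell_a\gets0$,\quad $v_a\gets\argmax_sG_a(s)$.
\WHILE{$t<T$}
\STATE $\lambda_a=\dfrac{(Bv)_a}{\sigma_a}+\dfrac{v_a}{\mu\omega_a}+\dfrac{2}{\mu t_a}$ for all $a$,\qquad $\tau=\min\Big\{T-t,\ \dfrac{1}{20\sum_a\lambda_a}\Big\}$.
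\STATE \emph{Advance:} $t\gets t+\tau$,\quad $X\gets X+\tau v$,\quad $Y\gets Y+\tau v$,\quad $\ell\gets\ell+\tau\lambda$.
\STATE Draw $a$ with probability $20\tau\lambda_a$. With the remaining probability, skip lines 6 and 8.
\STATE \emph{Extrapolate:} with $\kappa_a=(z_a-v_a)/(20\lambda_a)$, set $X_a\gets X_a+\kappa_a$ and $\ell_b\gets\ell_b+B_{ba}|\kappa_a|/\sigma_b$ for all $b$. Then refresh $a$.
\STATE Refresh every $b$ with $\ell_b>1/20$.
\STATE If $|X_a-Y_a|>Y_a/2$, \emph{abort} and return $\bar x=0$.
\ENDWHILE
\STATE Return $\bar x=X^x/T$.
\end{algorithmic}
\end{algorithm}

In Algorithm~\ref{alg:1}, $Y$ is $X$ without the extrapolations. The \emph{load} $\ell_a$ bounds how far coordinate $a$ has drifted since its last refresh. Lines 3 and 4 are carried out lazily, so refreshing $a$ touches only the nonzeros in its row or column.

\section{Convergence Analysis}
Until Theorem~\ref{thm:main}, the $h_i$ are nondecreasing and Assumption~\ref{as:1} holds. All proofs are in Appendix~\ref{app}. We begin with the effect of a single iteration.

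\begin{lemma}\label{lem:one}
Let $H^k=\sum_aH_a$ and $X^k$ be the values at the start of iteration $k$. Let $\tau_k$ be its step, and let $z^k$ be the vector \eqref{eq:z} after line 4. Then
\[
\E_k[X^{k+1}]=X^k+\tau_kz^k,\qquad
\E_k[H^{k+1}]+\tau_k\sum_a\phi_a(z^k_a)\le H^k.
\]
\end{lemma}
The inequality has no error term, although the step sizes and probabilities depend on the whole trajectory.

\subsection{Work}
\begin{lemma}\label{lem:work}
Algorithm~\ref{alg:1} makes at most $101\,dL/\mu$ iterations and aborts with probability at most $1/T$. It can be implemented in expected time $O(NL^2\log(2N)/\rho)$.
\end{lemma}

\subsection{Ergodic rates}\label{sec:erg}
For $x\ge0$ and $s\in\R$, write $F_s(x)=\sum_ih_i\big((Ax+s|A|x)_i\big)$.

\begin{theorem}\label{thm:mono}
The output of Algorithm~\ref{alg:1} lies in $[0,2R]^n$ and satisfies
\[
\E\,F_{-\rho}(\bar x)\le\min_{x\in[0,R]^n}F_\rho(x)+\delta .
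\]
\end{theorem}
Splitting signs and tightening the matrix slightly gives our main result.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{as:1} hold, with no monotonicity of the $h_i$. In expected time
\begin{equation}\label{eq:time}
O\Big(\frac N\rho\,\log(2N)\,\log^2\frac{2NKR}{\delta}\Big)
\end{equation}
one can compute $\bar x\in\R^n$ with
\[
\E\,F(\bar x)\le\min_{\|x\|_\infty\le R}F^{\rob}_\rho(x)+\delta .
\]
\end{theorem}

\begin{remark}[Step sizes in hindsight]
Let $x_\star$ minimize $F$, with $\|x_\star\|_\infty\le R$. Let $y_i$ be the Lipschitz constant of $h_i$ on the interval with center $(Ax_\star)_i$ and radius $\rho(|A||x_\star|)_i$. By \eqref{eq:rob} and Cauchy--Schwarz,
\[
\E\,F(\bar x)-F(x_\star)\le\rho\,y^\top|A||x_\star|+\delta\le\rho\,\|P^{-1}y\|_2\,\|Q^{-1}x_\star\|_2+\delta
\]
for \emph{all} positive diagonal $P,Q$ with $\|P|A|Q\|_2\le1$. The right side has the form of the primal-dual bound after $1/\rho$ passes over the data with step sizes $Q^2$ and $P^2$. The admissible pairs include the preconditioners of \cite{PC11}, as well as pairs tuned to $x_\star$ and $y$.
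\end{remark}

\subsection{Linear programs}
\begin{corollary}\label{cor:lp}
Let $A$ satisfy the first item of Assumption~\ref{as:1}, and suppose $Ax\le b$ has a solution in $[0,R]^n$. In expected time \eqref{eq:time} with $\rho=\varepsilon$, one can find $x\in[0,2R]^n$ with
\[
Ax-b\le\varepsilon|A|x+\delta\one .
\]
\end{corollary}
An equality constraint is treated as two inequalities. For $\min\{c^\top x: Ax\ge b,\ x\ge0\}$, apply the corollary to the optimality conditions, with $K$ bounding $A,b,c$ and $R$ bounding a primal-dual solution. This gives $x,y\ge0$ with
\[
b-Ax\le\varepsilon|A|x+\delta\one,\qquad
A^\top y-c\le\varepsilon|A|^\top y+\delta\one,\qquad
c^\top x-b^\top y\le\varepsilon(|c|^\top x+|b|^\top y)+\delta .
\]
If a row of $A$ has entries of one sign, then $(|A|x)_i=|(Ax)_i|$. So for packing and covering constraints, the corollary reduces to the usual multiplicative guarantee.

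Under a margin condition, the error disappears.

\begin{corollary}\label{cor:exact}
Let $A$ be as above, and suppose some $x_\star$ with $\|x_\star\|_\infty\le R$ satisfies $Ax_\star+\rho|A||x_\star|\le b-\delta\one$. In expected time \eqref{eq:time}, one can find $x\in\R^n$ with $Ax\le b$.
\end{corollary}

\begin{remark}[All margins at once]
Suppose the rows $A_i$ are separated by $u$ with $\ell_p$ margin $\theta$ after some unknown feature scaling $Q$. That is, $(Au)_i\ge\theta\|A_iQ\|_p\|Q^{-1}u\|_q>0$ for all $i$, where $1/p+1/q=1$. H\"older's inequality gives $Au\ge\theta|A||u|$. Scale $u$ so that $Au\ge4\cdot\one$. Corollary~\ref{cor:exact}, with $\rho=\theta/2$, $\delta=1$ and $R\ge\|u\|_\infty$, then solves $-Ax\le-\one$. A separator is thus found in time $\tilde O(N/\theta)$, with no knowledge of $p$ or $Q$.
\end{remark}

\section{Related works}
\paragraph{Primal-dual coordinate methods.}
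The extrapolation in line 6 follows SPDHG \cite{CERS18} and PURE-CD \cite{AFC20}: a sampled change is divided by its sampling rate and passed to the neighbors. Sharper complexity bounds for PURE-CD appear in \cite{ACW22}. These methods keep one metric, up to scalar schedules. We sample on both sides, and all step sizes and probabilities evolve. Paying for variance by a pull toward a stored point is familiar from variance reduction for variational inequalities \cite{AM22}. Growing per-coordinate regularizers go back to AdaGrad \cite{DHS11}, and invariance to feature scaling has been studied in online learning \cite{RML13}.

\paragraph{Width-independent algorithms.}
The use of skew-symmetry to cancel the first-order change of an exponential potential is due to Grigoriadis and Khachiyan \cite{GK95}. Koufogiannakis and Young \cite{KY14} combine it with nonuniform increments and amortize the work over constraints. The rate $1/\varepsilon$ was obtained for packing and covering in \cite{AO19,WRM16}, and recently in parallel by Diakonikolas and Kornowski \cite{DK26}. For mixed packing and covering, see \cite{Young14,BSW19}.

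A signed constraint $p^\top x\le c^\top x$ with $p,c\ge0$ reduces to that setting if a bound $s\ge p^\top x_\star$ is known. One adds a slack $u\ge0$ and writes $p^\top x+u\le s\le c^\top x+u$. The resulting error is $\varepsilon s$. Obtaining Corollary~\ref{cor:lp} in this way would require knowing the right $s$ for every row, which is the information our method learns.

\paragraph{General linear programs.}
Sherman \cite{Sherman17} attains the rate $1/\varepsilon$ with a normwise error. Interior point methods reach high accuracy, at the cost of linear system solves \cite{CLS19}, and can be made invariant under scaling \cite{DHNV20}. For linear systems, condition-free rates for the \emph{normwise} backward error are studied in \cite{DNR26}.

\paragraph{Limitations.}
Our algorithm is sequential, and we analyze it in exact arithmetic. On dense data that are already well scaled, the bounds for tuned PURE-CD and for variance reduction \cite{ACW22,CJST19} can be smaller than ours. We do not know whether their gain can be combined with scale-freeness. As always, a small backward error implies a small forward error only for well-conditioned instances. We report no experiments.

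\appendix
\section{Proofs}\label{app}
We use the following facts throughout.
\begin{itemize}
\item The constants satisfy $U\ge2$, $d\le2N$, $e^L\ge160N$ and $\mu\le1/10$.
\item The vectors $Y$ and $\sigma$ are nondecreasing, with $\one\le Y\le UT\one$ and $\sigma\le\mu BY$.
\item The difference $X_a-Y_a$ changes only when $a$ is drawn. Hence $Y/2\le X\le3Y/2$ at initialization and at the end of every iteration that does not abort.
\end{itemize}
Write $w=SX$. The optimality conditions for $\hat v_a$ and $z_a$ are
\begin{equation}\label{eq:opt}
w_a-\sigma_a\psi'(\hat v_a)\in t\,\partial\phi_a(\hat v_a),\qquad
w_a-\tfrac{\sigma_a}2\big(\psi'(z_a)+\psi'(v_a)\big)\in t\,\partial\phi_a(z_a).
\end{equation}

\subsection{Proof for the one iteration result}
We first show that frozen values stay close to current ones.

\begin{lemma}\label{lem:stab}
After line 4 of any iteration, for all $a$ and $b$:
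\begin{enumerate}
\item[(a)] $\mu(BY)_a\le1.1\,\sigma_a$, $\ Y_a\le1.1\,\omega_a$ and $t\le1.1\,t_a$;
\item[(b)] $|z_a-v_a|\le v_a/4$ and $(z_a-v_a)^2\le12\,v_aD(\hat v_a,v_a)$;
\item[(c)] $|\kappa_a|\le\mu\omega_a/80$ and $\mu B_{ba}\omega_a\le1.1\,\sigma_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Line 7 ensures $\ell_a\le1/20$ at the start of the iteration, and $\tau\lambda_a\le1/20$. So $\ell_a\le1/10$. Summing the advances since the last refresh of $a$ gives
\[
\ell_a\ge\frac{(BY)_a-\sigma_a/\mu}{\sigma_a}+\frac{Y_a-\omega_a}{\mu\omega_a}+\frac{2(t-t_a)}{\mu t_a}.
\]
All three terms are nonnegative, which proves (a).

For (b), let $w_a^0$ be the value of $w_a$ at the last refresh of $a$. By \eqref{eq:opt} at that time, $w_a^0-\sigma_a\psi'(v_a)=t_aq$ for some $q\in\partial\phi_a(v_a)$. We had $0\le X\le3Y/2$ then, so $|w_a^0|\le3\sigma_a/(2\mu)$. Also $L\le1/(2\mu)$. Hence $|q|\le2\sigma_a/(\mu t_a)$.

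Put $u=w_a-w_a^0-(t-t_a)q$. An advance changes $u$ by at most $\tau(Bv)_a+\tau|q|$, and an extrapolation at $b$ changes it by at most $B_{ab}|\kappa_b|$. Each change is at most $\sigma_a$ times the corresponding increase of $\ell_a$. Thus $|u|\le\sigma_a/10$.

Let $\beta=\log(\hat v_a/v_a)$ and $\alpha=\log(z_a/v_a)$. Monotonicity of $\partial\phi_a$, applied with \eqref{eq:opt} to the pairs $(\hat v_a,v_a)$ and $(z_a,\hat v_a)$, gives
\[
(u-\sigma_a\beta)\beta\ge0,\qquad(\beta-\alpha/2)(\alpha-\beta)\ge0 .
\]
Therefore $|\beta|\le1/10$ and $|\alpha|\le2|\beta|$. It follows that
\[
|z_a-v_a|\le v_a(e^{2|\beta|}-1)\le2.25\,v_a|\beta|,\qquad
D(\hat v_a,v_a)=v_a\int_0^\beta se^s\,\mathrm ds\ge0.45\,v_a\beta^2 .
\]
These two bounds imply (b).

For (c), we have $|\kappa_a|\le v_a/(80\lambda_a)$ and $\lambda_a\ge v_a/(\mu\omega_a)$. Finally, $\mu B_{ba}\omega_a\le\mu(BY)_b\le1.1\,\sigma_b$ by (a).
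\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Both $\tau=\tau_k$ and $z=z^k$ are determined before the draw. The expected extrapolation in coordinate $a$ is $20\tau\lambda_a\kappa_a=\tau(z_a-v_a)$, which gives the first claim. For the second, we follow $H=\sum_aH_a$ through the iteration.

\emph{Advance.} Bound each old $H_a$ from below by evaluating its objective at the new maximizer $z_a$. This shows that $H$ increases by at most
\begin{equation}\label{eq:adv}
\tau\langle z,Sv\rangle-\tau\sum_a\phi_a(z_a).
\end{equation}

\emph{Extrapolation.} As a function of $w_b$, the value $H_b$ is differentiable with derivative $z_b$. By \eqref{eq:opt} and monotonicity, $\log z_b$ is $(2/\sigma_b)$-Lipschitz in $w_b$. So changing $w_b$ by $\Delta$, with $|\Delta|\le\sigma_b/2$, increases $H_b$ by at most
\[
\tfrac12\sigma_bz_b\big(e^{2\Delta/\sigma_b}-1\big)\le z_b\Delta+2z_b\Delta^2/\sigma_b .
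\]
If $a$ is drawn, then $\Delta=S_{ba}\kappa_a$, and $|\Delta|\le\sigma_b/2$ by Lemma~\ref{lem:stab}(c). By Lemma~\ref{lem:stab}(b,c) and the symmetry of $B$, the quadratic terms sum to
\[
2\kappa_a^2\sum_b\frac{z_bB_{ba}^2}{\sigma_b}
\le\frac{11}{4}\,\kappa_a^2\,\frac{(Bv)_a}{\mu\omega_a}
=\frac{11}{4}\,\kappa_a^2\,\frac{\sigma_a}{v_a}\cdot\frac{(Bv)_a}{\sigma_a}\cdot\frac{v_a}{\mu\omega_a}
\le\frac{\sigma_a\kappa_a^2\lambda_a^2}{v_a}.
\]
The last step uses $rs\le(r+s)^2/4$. The right side equals $\sigma_a(z_a-v_a)^2/(400v_a)$, which is at most $\frac{\sigma_a}2D(\hat v_a,v_a)$. Thus the extrapolation increases $H$ by at most
\begin{equation}\label{eq:ext}
\kappa_a\sum_bz_bS_{ba}+\frac{\sigma_a}2D(\hat v_a,v_a).
\end{equation}
Since $S_{aa}=0$, it does not change $G_a$ or $\hat v_a$.

\emph{Refresh.} Before any coordinate $b$ is refreshed, $H_b\ge\max G_b+\frac{\sigma_b}2D(\hat v_b,v_b)$. The refresh does not decrease $\sigma_b$, and $\psi\ge0$, so it does not increase $\max G_b$. Afterwards $v_b=\hat v_b$, so \eqref{eq:opt} gives $z_b=v_b$ and $H_b=\max G_b$. The other $H_{b'}$ are unaffected. Hence no refresh increases $H$, and the refresh of $a$ cancels the second term of \eqref{eq:ext}.

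The first term of \eqref{eq:ext} has expectation $\tau\langle z,S(z-v)\rangle$. Adding \eqref{eq:adv} and using $\langle z,Sz\rangle=0$ completes the proof.
\end{proof}

\subsection{Proof for the work bound}
\begin{proof}[Proof of Lemma~\ref{lem:work}]
\emph{Iterations.} By Lemma~\ref{lem:stab}(a), each advance satisfies
\[
\tau\lambda_a\le\frac{1.1}{\mu}\Big(\Delta\log(BY)_a+\Delta\log Y_a+2\,\Delta\log t\Big),
\]
where $\Delta$ denotes the increment in that advance. Each logarithm grows by at most $L$ over the run. So, on every trajectory,
\begin{equation}\label{eq:action}
\Lambda_a:=\sum_k\tau_k\lambda_a^k\le5L/\mu .
\end{equation}
Every iteration except possibly the last has $\sum_a\tau\lambda_a=1/20$. Hence there are at most $\bar k=101\,dL/\mu$ iterations.

\emph{Refreshes.} Coordinate $a$ is drawn $20\,\E\Lambda_a$ times in expectation. In one iteration, the expected load that it receives from extrapolations is
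\[
\sum_b\tau B_{ab}|z_b-v_b|/\sigma_a\le\tau\lambda_a/4 .
\]
Each refresh in line 7 removes more than $1/20$ of load, so line 7 refreshes $a$ at most $25\,\E\Lambda_a$ times in expectation. By \eqref{eq:action}, the expected total is $O(L/\mu)=O(L^2/\rho)$.

\emph{Implementation.} Call $a$ and $b$ neighbors if $B_{ab}\ne0$. Between executions of line 6 or 7 at $a$ or at a neighbor of $a$, the quantities $X_a$, $Y_a$, $w_a$, $(BY)_a$ and $\ell_a$ are affine functions of $t$. Their slopes are $v_a$, $v_a$, $(Sv)_a$, $(Bv)_a$ and $\lambda_a$. We store these affine functions, so an advance only changes $t$.

Keep the $\lambda_a$ in a binary tree of partial sums, which supplies $\tau$ and the draw. Keep in a heap the times at which each $\ell_a$ reaches $1/20$, which supplies the coordinates for line 7. Only the drawn $z_a$ is ever computed. An extrapolation or refresh at $a$ then takes $O(\log d)$ operations per neighbor and one scalar maximization. The numbers of neighbors sum to $2N$, which gives the stated time.

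\emph{Abort.} Fix $a$. Let $Y_a^k$ be the value after the advance of iteration $k$. Let $\xi_k=|\kappa_a|$ if $a$ is drawn in that iteration, and $\xi_k=0$ otherwise. Define
\[
\zeta_k=\frac{\xi_k-\tau_kv_a^k/3}{Y_a^k},
\]
with $\zeta_k=0$ after termination. By Lemma~\ref{lem:stab}, $20\xi_k/(\mu Y_a^k)\le1/4$ and $\E_k\xi_k\le\tau_kv_a^k/4$. Since $e^s\le1+4s/3$ on $[0,1/4]$, we obtain $\E_k\exp(20\zeta_k/\mu)\le1$.

For each starting index $i$, the maximal inequality for nonnegative supermartingales now gives
\[
\Pr\Big(\exists j\ge i:\ \sum_{k=i}^j\zeta_k>\frac16\Big)\le e^{-10/(3\mu)}=e^{-20L/(3\rho)} .
\]
Suppose none of these events occurs. The weights $Y_a^k$ are positive and nondecreasing, so summation by parts gives $\sum_{k\le j}Y_a^k\zeta_k\le Y_a^j/6$ for every $j$. Then $|X_a-Y_a|\le\sum_{k\le j}\xi_k\le Y_a^j/3+Y_a^j/6$ after iteration $j$, and $a$ causes no abort.

A union bound over $a$ and $i$ bounds the abort probability by $d\bar k\,e^{-20L/(3\rho)}$. Since $d\le e^L/80$ and $T\le e^L$,
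\[
d\bar kT=202\,d^2L^2T/\rho\le e^{3L}(L/\rho)^2\le e^{4L/\rho}.
\]
So the abort probability is at most $1/T$.
\end{proof}

\subsection{Proofs for the ergodic rates}
\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Without an abort, $0\le\bar x_j\le3Y_j/(2T)\le\frac32(R+\gamma)\le2R$.

Adding a constant to $h_i$ does not change the algorithm, so assume $h_i(0)=0$. Then every $\phi_a$ has minimum $0$. For the dual coordinate of row $i$, $\phi_a^*(s)=h_i(s)+\gamma s$. Let $\hat F_s$ be defined as $F_s$, with these functions in place of the $h_i$.

Fix $x^\circ\in[0,R]^n$, and put $x=x^\circ+\gamma\one$ and $c=(A+\rho|A|)x$. Then $\|c\|_1\le2NKU\le W$ and $|\hat F_\rho(x)|\le2W$. At termination, define
\[
M=H+\sum_k\tau_k\sum_a\phi_a(z_a^k)+\Big\langle c,\ X^y-\one-\sum_k\tau_k(z^k)^y\Big\rangle .
\]
The number of iterations is bounded, so Lemma~\ref{lem:one} gives $\E M\le H^1$. Initially $H_a=\max G_a\le U(B\one)_a$. Hence $\E M\le2NKU\le W$. We now bound $M$ from below, using $H_a\ge\max G_a$.

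\emph{No abort.} In this case $t=T$ and $Y\le2X$, so $L\sigma\le\rho BX$. For the dual coordinate $a$ of row $i$, the bound $\psi(s)\le Ls$ gives
\[
\max G_a\ge\max_s\big\{\big((A-\rho|A|)X^x\big)_i\,s-T\phi_a(s)\big\}
=T\phi_a^*\big(((A-\rho|A|)\bar x)_i\big).
\]
These terms sum to $T\hat F_{-\rho}(\bar x)$. For the primal coordinates, evaluate $G_j$ at $x_j$:
\[
\sum_jG_j(x_j)\ge-\langle X^y,Ax\rangle-\rho\langle X^y,|A|x\rangle=-\langle c,X^y\rangle .
\]
By the Fenchel--Young inequality, $\langle c,(z^k)^y\rangle-\sum_a\phi_a(z_a^k)\le\hat F_\rho(x)$ for every $k$. Since $\sum_k\tau_k=T-1$, we conclude that
\[
M\ge T\hat F_{-\rho}(\bar x)-(T-1)\hat F_\rho(x)-W .
\]

\emph{Abort.} The last extrapolation has size at most $Y_a/80$, so $0\le X\le2Y\le2UT\one$. Evaluating each $G_a$ at a minimizer of $\phi_a$ gives
\[
H\ge-U\sum_a\big(|w_a|+L\sigma_a\big)\ge-\tfrac52U\sum_a(BY)_a\ge-5WT .
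\]
The second term of $M$ is nonnegative, and the third is at least $-2UT\|c\|_1\ge-4WT$. So $M\ge-9WT$. Also $\hat F_{-\rho}(\bar x)=\hat F_{-\rho}(0)=0$.

Let $p\le1/T$ be the abort probability. Combining the two cases with $\E M\le W$ gives
\[
\E\,\hat F_{-\rho}(\bar x)\le(1-p)\Big(1-\frac1T\Big)\hat F_\rho(x)+\frac{2W}T+9Wp
\le\hat F_\rho(x)+\frac{15W}T .
\]
It remains to remove the shift by $\gamma$. Since $\|\bar x\|_\infty\le2U$ and the $h_i$ are $K$-Lipschitz,
\[
|\hat F_{-\rho}(\bar x)-F_{-\rho}(\bar x)|\le2\gamma W,\qquad
\hat F_\rho(x)\le F_\rho(x^\circ)+2\gamma W .
\]
The total error is at most $19W/T\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $x=x^+-x^-$ with $x^\pm\ge0$, and build a problem with nondecreasing functions as follows.
\begin{itemize}
\item If $h_i$ is nondecreasing, use the row $(A_i,-A_i)$ with $h_i$.
\item If $h_i$ is nonincreasing and not constant, use the row $(-A_i,A_i)$ with $s\mapsto h_i(-s)$.
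\item Otherwise $h_i$ has a minimizer $s_0$, and we may assume $h_i(s_0)=0$. Use both rows, with
\[
h_i^+(s)=h_i(\max\{s,s_0\}),\qquad h_i^-(s)=h_i(\min\{-s,s_0\}).
\]
Then $h_i(s)=h_i^+(s)+h_i^-(-s)$.
\end{itemize}
In the last case, the conjugates of $h_i^\pm$ are the restrictions of $h_i^*(\pm\,\cdot)$ to $[0,\infty)$. So in every case Assumption~\ref{as:1} provides the required scalar maximizations.

Let $\tilde A$ be the resulting matrix. Run Algorithm~\ref{alg:1} on $A'=\tilde A+\frac\rho4|\tilde A|$ with accuracy $\rho/5$. This matrix has at most $4N$ nonzeros, each of size at most $2K$, so Lemma~\ref{lem:work} gives the time \eqref{eq:time}. Since $|A'|\le\frac54|\tilde A|$,
\[
\tilde A\le A'-\tfrac\rho5|A'|,\qquad A'+\tfrac\rho5|A'|\le\tilde A+\tfrac\rho2|\tilde A| .
\]
Let $(\bar x^+,\bar x^-)$ be the output and $\bar x=\bar x^+-\bar x^-$. By the first inequality and monotonicity, the left side of Theorem~\ref{thm:mono} is at least $\E F(\bar x)$.

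For the right side, take the positive and negative parts of any $x$ with $\|x\|_\infty\le R$. Fix $i$, and put $s=(Ax)_i$ and $e=\frac\rho2(|A||x|)_i$. By the second inequality, it suffices to show that the new functions for row $i$, with their arguments increased by $e$, sum to at most
\[
\bar h:=\max_{|r|\le2e}h_i(s+r).
\]
This is clear if $h_i$ is monotone, or if one of $h_i^+(s+e)$ and $h_i^-(-s+e)$ is zero. Otherwise $p=s+e-s_0$ and $q=s_0-s+e$ are positive, and $p+q=2e$. Convexity of $h_i$ and $h_i(s_0)=0$ give
\[
h_i(s_0+p)+h_i(s_0-q)\le\Big(\frac p{p+e}+\frac q{q+e}\Big)\bar h\le\bar h ,
\]
where the last step uses concavity of $p\mapsto p/(p+e)$. Summing over $i$ and using \eqref{eq:rob} proves the theorem.
\end{proof}

\subsection{Proofs for linear programs}
\begin{proof}[Proof of Corollary~\ref{cor:lp}]
Take $h_i(s)=\max\{0,s-b_i\}$. Run Algorithm~\ref{alg:1} on $A'=A-\frac\varepsilon2|A|$ with $\rho=\varepsilon/3$ and tolerance $\delta/2$. Since $|A'|\le\frac32|A|$,
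\[
A-\varepsilon|A|\le A'-\rho|A'|,\qquad A'+\rho|A'|\le A .
\]
A feasible point therefore has $F_\rho=0$, and Theorem~\ref{thm:mono} gives
\[
\E\sum_i\max\big\{0,\ (A\bar x-\varepsilon|A|\bar x-b)_i\big\}\le\delta/2 .
\]
By Markov's inequality, the sum is at most $\delta$ with probability at least $1/2$. This can be checked in time $O(N)$, so we repeat independently until it holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Take $h_i(s)=\max\{0,s-b_i+\delta\}$, so that $F_\rho^{\rob}(x_\star)=0$. Apply Theorem~\ref{thm:main} with tolerance $\delta/2$. With probability at least $1/2$ we have $F(\bar x)\le\delta$, which implies $A\bar x\le b$. Again we check and repeat.
\end{proof}

\end{document}
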